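\documentclass[12pt,reqno,a4paper]{amsart}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\numberwithin{equation}{section}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}

\newcommand{\R}{\mathbb R}
\newcommand{\eps}{\varepsilon}
\renewcommand{\phi}{\varphi}
\newcommand{\dd}{\,\mathrm d}
\newcommand{\1}{\mathbf 1}
\newcommand{\e}{\mathrm e}
\newcommand{\im}{\mathrm i}
\newcommand{\qd}{\mathfrak d}
\newcommand{\qq}{\mathfrak q}
\newcommand{\qj}{\mathfrak j}
\newcommand{\Cc}{C_{\mathrm c}^\infty}
\newcommand{\HS}{\mathcal H_0}
\newcommand{\Dev}{\mathcal D}
\DeclareMathOperator{\supp}{supp}
\DeclareMathOperator{\diag}{diag}
\DeclareMathOperator{\dv}{div}

\begin{document}

\title[Nonlocal operators as Dirichlet-to-Neumann maps]
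{Characterisation of Dirichlet-to-Neumann maps of integrable
conductivities in dimension at least three}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We determine which operators are Dirichlet-to-Neumann maps in
dimension at least three, for conductivities that are locally
uniformly elliptic in the interior and integrable up to the boundary.
On a bounded domain they are precisely the jump operators whose
kernel, relative to some finite measure, is bounded below, completely
positive and non-integrable over every non-null square. The
conductivity can always be taken smooth and scalar. In the half-space
the same criterion decides which jump operators have an extension of
Caffarelli--Silvestre type. All continuous kernels comparable to that
of a fractional Laplacian have one, while some measurable ones do not.
\end{abstract}

\maketitle

\section{Introduction}

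The Dirichlet-to-Neumann map of an equation $\dv(\sigma\nabla u)=0$ is
a nonlocal operator on the boundary, and two large subjects rest on
this fact. In Calder\'on's problem~\cite{Ca} one knows the map and
tries to recover the conductivity $\sigma$. In the extension technique
of Molchanov and Ostrovskii~\cite{MO} and of Caffarelli and
Silvestre~\cite{CS} one starts from a nonlocal operator and looks for
a local equation which produces it.

Both subjects lead to the question of which operators are
Dirichlet-to-Neumann maps at all. It is raised
in~\cite[Sec.~7]{CS}. Kwa\'snicki~\cite[Sec.~1]{Kw}, working in the
half-plane, records it as open once the coefficients depend on all the
variables. In inverse problems it is known as the range
characterisation problem; see~\cite{CMMS} for its present state.

Exact realisations have been found for operators with a special
structure. Conductivities which depend only on the distance from the
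boundary of a half-space correspond to complete Bernstein functions of
the Laplacian~\cite{KM}, with a non-symmetric counterpart
in~\cite{Kw}. Fractional powers of second order operators are treated
in~\cite{ST}. In the plane the kernel is subject to determinant
inequalities~\cite{IM}, analogous to those for planar
networks~\cite{CdV}.

For general coefficients there are results of two other kinds. The
Doob--Na\"im formula~\cite{Do}, extended to a wide setting by Kajino
and Murugan~\cite{KaM}, represents the map by a kernel relative to
harmonic measure, but does not say which kernels occur. On the other
hand, thin highly conducting fibres create nonlocal terms in the
limit, cf.~\cite{Mo}. Camar-Eddine and Seppecher~\cite{CES} proved
that in three dimensions every Dirichlet form vanishing on constants
is a limit of diffusion forms. This describes a closure, and leaves
open which forms are attained.

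Our purpose is to describe the range itself in dimension $d\ge3$. We
admit all symmetric conductivities which are uniformly elliptic on
compact subsets of the domain and locally integrable up to the
boundary. This class contains the weights $t^{1-2s}$ of~\cite{CS}. We
prove that on a bounded domain the Dirichlet-to-Neumann forms are
exactly the finite forms
\begin{equation*}
 \frac12\iint\bigl(f(x)-f(y)\bigr)^2\,\theta(x,y)\dd\omega(x)\dd\omega(y),
\end{equation*}
where $\omega$ is a finite measure on the boundary and $\theta$ has
three properties: $\theta\ge1$; $\theta$ is a superposition of
products $a(x)a(y)$ with $a\ge0$; and $\theta$ has infinite integral
over $E\times E$ whenever $\omega(E)>0$. In the half-space the same
conditions single out the jump forms which have an extension. A smooth
scalar conductivity always suffices, cf.\ Theorem~\ref{thm:main}.

For the usual singular kernels the criterion reduces to a
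measure-theoretic version of lower semicontinuity
(Corollaries~\ref{cor:kernel} and~\ref{cor:levy}). Thus every
continuous symmetric kernel comparable to $|x-y|^{-n-2s}$ has an
extension. So does every positive, radially decreasing L\'evy kernel
of infinite mass, including those of order zero. Measurability alone
is not enough, even for translation invariant kernels.

Necessity is proved by switching on an absorbing potential, in the
manner of the Feller measures of~\cite[Ch.~5]{CF}. For sufficiency we
place finite resistor networks in layers accumulating at the boundary.
Producing jumps by non-crossing fibres is the idea
of~\cite{Mo,CES}. Synthesising a coupling on a graph with auxiliary
vertices and then thickening the graph on a finer scale is a technique
used in~\cite{EP}. To obtain an equality rather than an approximation,
we keep the kernel built so far strictly below the target, so that the
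next layer can repair all errors by \emph{adding} conductances.
Complete positivity and the singularity on the diagonal supply the
contacts through which each layer is attached. The resulting
conductivities are in general not uniformly elliptic up to the
boundary, and we make no claim about the planar case.

The paper is organised as follows. Section~\ref{sec:models} introduces
the two kinds of forms to be compared. Necessity of the conditions is
proved in Section~\ref{sec:nec} and sufficiency in
Section~\ref{sec:suff}. In Section~\ref{sec:char} we combine them and
work out the consequences for explicit kernels.

\section{The boundary and bulk models}\label{sec:models}

Throughout, $d=n+1\ge3$, and $\Omega\subset\R^d$ is either the
half-space $\R^n\times(0,\infty)$ or a bounded domain with smooth
connected boundary. We put $\Gamma=\partial\Omega$ and denote by $t$
the distance to $\Gamma$. Sets such as $\{t\le\delta\}$ are subsets of
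$\overline\Omega$. We fix $t_0\in(0,1]$ such that the normal
coordinates $z=(x,t)$, $x\in\Gamma$, are valid on $\{t\le t_0\}$. The
ball of radius $R$ about the origin of $\R^d$ is $B_R$. Functions are
real unless stated otherwise, and $(a\otimes b)(x,y)=a(x)b(y)$.

\subsection{Jump forms}

A \emph{jump measure} is a symmetric Borel measure $J$ on the
complement of the diagonal in $\Gamma\times\Gamma$ such that
$\int w_R\dd J<\infty$ for every $R$, where
\begin{equation*}
 w_R(x,y):=\min\{1,|x-y|^2\}\,\1_{\{\min(|x|,|y|)\le R\}}.
\end{equation*}
Its \emph{jump form} is
\begin{equation*}
 \qj_J(f):=\frac12\int\bigl(f(x)-f(y)\bigr)^2\dd J(x,y),
 \qquad f\in\Cc(\Gamma).
\end{equation*}

A \emph{step function} is a finite linear combination of indicators of
bounded Borel subsets of $\Gamma$. A \emph{step kernel} is a finite
sum of products $a\otimes b$ of step functions. Let $\omega$ be a
finite Borel measure on $\Gamma$. A symmetric Borel kernel
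$\theta\colon\Gamma\times\Gamma\to[0,\infty]$, considered up to
$\omega\otimes\omega$-null sets, will be called
\begin{itemize}
\item \emph{completely positive} if
 $\theta(x,y)=\int_\Xi a(x,\xi)a(y,\xi)\dd\xi$ for a $\sigma$-finite
 standard Borel measure space $\Xi$ and a Borel function $a\ge0$;
\item \emph{diagonally singular} if
 $\iint_{E\times E}\theta\dd\omega\dd\omega=\infty$ for every Borel
 set $E$ with $\omega(E)>0$;
\item \emph{virtually lower semicontinuous} if it is the supremum of
 countably many kernels $c\,\1_A\otimes\1_B$, with $c\ge0$ and $A,B$
 bounded Borel sets.
\end{itemize}
The last property means that $\theta$ is an increasing limit of
non-negative symmetric step kernels. It depends only on the null sets
of $\omega$, and every lower semicontinuous kernel has it. The name
follows the virtual continuity of~\cite{VZP}.

\begin{lemma}\label{lem:cp}
A completely positive kernel $\theta$ is the increasing limit of
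bounded kernels $\theta_N\ge0$ with the following property. For every
$\eps>0$ there are a bounded Borel set $U$ with
$\omega(\Gamma\setminus U)\le\eps$ and finitely many step functions
$a_i\ge0$ such that
\begin{equation*}
 \Bigl|\theta_N-\sum_ia_i\otimes a_i\Bigr|\le\eps
 \quad\text{on }U\times U.
\end{equation*}
In particular, $\theta$ is virtually lower semicontinuous.
\end{lemma}

\begin{proof}
Exhaust $\Xi$ by an increasing sequence of sets $\Xi_N$ of finite
measure. Then $\tau(x):=\min\{a(x,\cdot),N\}\1_{\Xi_N}$ is a bounded
Borel map into the separable space $L^2(\Xi)$, and we put
$\theta_N(x,y):=\langle\tau(x),\tau(y)\rangle$. On a bounded set $U$
of nearly full measure, $\tau$ is uniformly close to a Borel map
$\tilde\tau$ with finitely many values, each a non-negative simple
function. Write $\tilde\tau(x)=\sum_ia_i(x)|Y_i|^{-1/2}\1_{Y_i}$ with
disjoint sets $Y_i\subset\Xi$ of finite positive measure, and put
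$a_i=0$ off $U$. This gives the approximation.

The step kernels $(\sum_ia_i\otimes a_i-\eps)_+$ lie below $\theta$.
Their supremum over all $N$ and $\eps=2^{-j}$ equals $\theta$ almost
everywhere.
\end{proof}

\subsection{Conductivities}

A \emph{conductivity} is a measurable field $\sigma$ of symmetric
positive definite matrices on $\Omega$ such that $\sigma$ and
$\sigma^{-1}$ are bounded on compact subsets of $\Omega$, and $\sigma$
is integrable over $\Omega\cap B_R$ for every $R$. Its energy form and
its \emph{Dirichlet-to-Neumann form} are
\begin{equation*}
 \qd(u):=\int_\Omega\sigma\nabla u\cdot\nabla u\dd z,
 \qquad
 \qq_\sigma(f):=\inf\bigl\{\qd(F): F\in\Cc(\R^d),\ F|_\Gamma=f\bigr\},
\end{equation*}
for $f\in\Cc(\Gamma)$. The associated bilinear forms are denoted by
the same letters. For bounded $\Omega$ and uniformly elliptic $\sigma$
this is the customary definition.

\begin{lemma}\label{lem:transient}
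If $\qq_\sigma\ne0$, then for every compact $D\subset\Omega$ there is
a constant $C_D$ such that $\|\psi\|_{L^2(D)}^2\le C_D\,\qd(\psi)$ for
all $\psi\in\Cc(\Omega)$.
\end{lemma}

\begin{proof}
By the Poincar\'e inequality on relatively compact subdomains, it
suffices to bound the mean of $\psi$ over one fixed ball. If this is
impossible, there are $\psi_k$ with mean one and $\qd(\psi_k)\to0$.
Then $\psi_k\to1$ in $L^2_{\mathrm{loc}}(\Omega)$. After truncation
and mollification we may assume $0\le\psi_k\le1$. For every
$F\in\Cc(\R^d)$, dominated convergence gives
\begin{equation*}
 \qd\bigl((1-\psi_k)F\bigr)
 \le2\int_\Omega(1-\psi_k)^2\sigma\nabla F\cdot\nabla F\dd z
   +2\|F\|_\infty^2\,\qd(\psi_k)\to0 .
\end{equation*}
Hence $\qq_\sigma=0$.
\end{proof}

Assume for the rest of this section that $\qq_\sigma\ne0$. The
completion $\HS$ of $\Cc(\Omega)$ in the norm $\qd^{1/2}$ is then a
subspace of $H^1_{\mathrm{loc}}(\Omega)$. By mollification and weak
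compactness it has the following property:
\begin{equation}\label{eq:closure}
 \parbox{0.84\textwidth}{if $\psi_k$ are Lipschitz with compact
 support in $\Omega$, $\sup_k\qd(\psi_k)<\infty$ and $\psi_k\to\psi$
 in $L^2_{\mathrm{loc}}(\Omega)$, then $\psi\in\HS$.}
\end{equation}
If $F\in\Cc(\R^d)$ vanishes on $\Gamma$, the functions
$F\min\{1,(kt-1)_+\}$ have uniformly bounded gradients, so $F\in\HS$.
The affine space $F+\HS$ therefore depends only on $f=F|_\Gamma$.

Let $V\ge0$ be bounded with compact support in $\Omega$. We denote by
$H^Vf$ the minimiser of $\qd^V(u):=\qd(u)+\int Vu^2\dd z$ in $F+\HS$,
and by $\qq^V(f)$ the minimum. The minimiser is characterised by
$\qd^V$-orthogonality to $\HS$. We write $H:=H^0$ and note that
$\qq^0=\qq_\sigma$.

\begin{lemma}\label{lem:compare}
Let $0\le V\le W$ be bounded and supported in a compact set
$D\subset\Omega$. Then
\begin{gather}
 0\le H^Wf\le H^Vf\le\sup f\qquad\text{if }f\ge0,\label{eq:max}\\
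 \|H^Vf-H^Wf\|_{L^2(D)}\le C_D\|W-V\|_\infty\|H^Wf\|_{L^2(D)},
 \label{eq:lip}\\
 \qq^W(f,g)-\qq^V(f,g)=\int_\Omega(W-V)\,H^Vf\,H^Wg\dd z.
 \label{eq:diff}
\end{gather}
\end{lemma}

\begin{proof}
For $f\ge0$ choose $0\le F\le\sup f$ and let $u=H^Vf$. Approximating
$u-F$ by test functions, we see from~\eqref{eq:closure} that $u_-$ and
$(u-\sup f)_+$ belong to $\HS$. Testing the equation with them shows
that both vanish.

For any $f$, the function $\psi=H^Vf-H^Wf\in\HS$ satisfies
\begin{equation*}
 \qd^V(\psi,\eta)=\int_\Omega(W-V)\,H^Wf\,\eta\dd z,
 \qquad\eta\in\HS.
\end{equation*}
The choice $\eta=\psi_-$ completes~\eqref{eq:max}. The choice
$\eta=\psi$, together with Lemma~\ref{lem:transient},
gives~\eqref{eq:lip}. Finally, orthogonality yields
$\qq^W(f,g)=\qd^W(H^Vf,H^Wg)$ and $\qq^V(f,g)=\qd^V(H^Vf,H^Wg)$,
whence~\eqref{eq:diff}.
\end{proof}

\begin{remark}\label{rem:pde}
Let $\sigma$ be a smooth scalar conductivity in the half-space. Then
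$u=Hf$ is a bounded smooth solution of $\dv(\sigma\nabla u)=0$.
Integration by parts over $\{t>\tau\}$ gives
\begin{equation*}
 -\lim_{\tau\to0}\int_{\R^n}(\sigma\partial_tu)(x,\tau)\,g(x)\dd x
 =\qq_\sigma(f,g),\qquad g\in\Cc(\R^n).
\end{equation*}
Thus $\qq_\sigma=\qj_J$ says that the weighted normal derivative of
$u$ converges, as a distribution, to the jump operator applied to $f$.
\end{remark}

\section{Structure of Dirichlet-to-Neumann forms}\label{sec:nec}

We first derive the necessary conditions. In the two lemmas below
$\sigma$ is a conductivity with $\qq_\sigma\ne0$. Choose increasing
compact sets $D_l\subset\Omega$, $l\ge1$, whose interiors are
non-empty and cover $\Omega$. Put $V_0=0$ and $V_l=l\,\1_{D_l}$, and
define $V_\lambda$ for all $\lambda\ge0$ by linear interpolation. We
abbreviate $H^\lambda=H^{V_\lambda}$ and
$\qq^\lambda=\qq^{V_\lambda}$.

Two classical facts will be used. Weak solutions of
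$\dv(\sigma\nabla u)=0$ in $\Omega$ are continuous, and the
non-negative ones obey Harnack's inequality $\sup_Du\le C_D\inf_Du$ on
compact sets $D$~\cite[Ch.~8]{GT}. Every bounded operator from
$L^1(\omega)$, $\omega$ finite, into a separable Hilbert space has the
form $f\mapsto\int f\tau\dd\omega$ with $\tau$ bounded and
measurable~\cite[Ch.~III]{DU}.

\begin{lemma}\label{lem:harm}
There is a finite measure $\omega$ on $\Gamma$ such that the operators
$H^\lambda$ extend to $L^1(\omega)$ and satisfy, for compact
$D\subset\Omega$,
\begin{equation}\label{eq:harnack}
 \|H^\lambda f\|_{L^\infty(D)}\le C_D\|f\|_{L^1(\omega)},
 \qquad
 \inf_DHf\ge C_D^{-1}\int f\dd\omega\quad\text{if }f\ge0 .
\end{equation}
For every $f\in L^1(\omega)$ the function $Hf$ is a weak solution, and
$H^\lambda f\to0$ in $L^2_{\mathrm{loc}}(\Omega)$ as
$\lambda\to\infty$.
\end{lemma}

\begin{proof}
Fix $z_0\in\Omega$. By~\eqref{eq:max}, $Hf(z_0)=\int f\dd\omega$ for a
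finite measure $\omega$. If $f,g\in\Cc(\Gamma)$ and $g\ge|f|$, then
$|H^\lambda f|\le Hg$. Harnack's inequality now
gives~\eqref{eq:harnack} for smooth $f$, and the extension follows by
density. Locally uniform limits of solutions are solutions, by
Caccioppoli's inequality.

It suffices to prove the last claim for smooth $f\ge0$. Take an
extension $F$ vanishing on $D$. If $D\subset D_l$ and $\lambda\ge l$,
then by~\eqref{eq:max}
\begin{equation*}
 l\,\|H^\lambda f\|_{L^2(D)}^2\le l\,\|H^{l\1_D}f\|_{L^2(D)}^2\le\qd(F).
 \qedhere
\end{equation*}
\end{proof}

\begin{lemma}\label{lem:theta}
There are bounded kernels $\theta_\lambda\ge0$, increasing with
$\lambda$, such that
\begin{equation}\label{eq:theta}
 \qq^\lambda(f,g)-\qq_\sigma(f,g)
 =\iint\theta_\lambda\,(f\otimes g)\dd\omega\dd\omega .
\end{equation}
Their limit $\theta$ is completely positive, diagonally singular and
bounded below by a positive constant.
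\end{lemma}

\begin{proof}
By~\eqref{eq:lip} and~\eqref{eq:diff}, the left side
of~\eqref{eq:theta} equals
\begin{equation*}
 \int_0^\lambda\!\!\int_\Omega\partial_sV_s\;H^sf\,H^sg\dd z\dd s .
\end{equation*}
The map $f\mapsto(\partial_sV_s)^{1/2}H^sf$ preserves positivity.
By~\eqref{eq:harnack} it is bounded from $L^1(\omega)$ into
$L^2((l,l+1)\times\Omega)$ for each $l\ge0$. It is therefore
represented by a kernel $a(x;s,z)\ge0$, which can be chosen jointly
measurable. Then~\eqref{eq:theta} holds with
\begin{equation*}
 \theta_\lambda(x,y):=\int_0^\lambda\!\!\int_\Omega
 a(x;s,z)\,a(y;s,z)\dd z\dd s .
\end{equation*}
These kernels are bounded and increase to a completely positive limit.

For $\lambda\le1$ and $f,g\ge0$, the relations~\eqref{eq:lip},
\eqref{eq:diff} and~\eqref{eq:harnack} give
\begin{equation*}
 \qq^\lambda(f,g)-\qq_\sigma(f,g)=\lambda\int_{D_1}Hf\,H^\lambda g\dd z
 \ge\lambda(c-C\lambda)\int f\dd\omega\int g\dd\omega
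\end{equation*}
with $c>0$. A small $\lambda$ yields the lower bound for $\theta$.

For smooth $f$ we have $Hf-H^\lambda f\in\HS$ and
\begin{equation*}
 \qd(Hf-H^\lambda f)=\qd(H^\lambda f)-\qd(Hf)
 \le\iint\theta_\lambda\,(f\otimes f)\dd\omega\dd\omega .
\end{equation*}
Since $\theta_\lambda$ is bounded, the membership in $\HS$ and the
inequality between the outer terms extend to $f\in L^1(\omega)$. Let
$f=\1_E$ and suppose that $\theta$ is integrable over $E\times E$.
Then $Hf-H^\lambda f$ is bounded in $\HS$ and converges locally to
$Hf$, so $Hf\in\HS$. Being a solution, $Hf$ is orthogonal to the dense
subspace $\Cc(\Omega)$. Hence $Hf=0$, and~\eqref{eq:harnack} gives
$\omega(E)=0$.
\end{proof}

\begin{theorem}\label{thm:nec}
For every conductivity $\sigma$ there are a finite measure $\omega$
and a completely positive, diagonally singular kernel $\theta\ge1$
with the following properties. Let $J_\sigma$ be the restriction of
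$\theta\,\omega\otimes\omega$ to the complement of the diagonal.
\begin{enumerate}
\item[(a)] If $\qq_\sigma=\qj_J$ for a jump measure $J$, then
 $J=J_\sigma$.
\item[(b)] If $\Omega$ is bounded, then $J_\sigma$ is a jump measure
 and $\qq_\sigma=\qj_{J_\sigma}$.
\end{enumerate}
\end{theorem}

\begin{proof}
If $\qq_\sigma=0$, take $\omega=0$. Otherwise take $\omega$ and
$\theta$ from the two lemmas. The normalisation $\theta\ge1$ is
achieved at the end by multiplying $\omega$ by a constant and dividing
$\theta$ by its square.

Extend the forms to complex functions as Hermitian forms. Let
$0\le f\in\Cc(\Gamma)$ have an extension $F\ge0$, and let
$\phi\in\Cc(\R^d)$. We claim that
\begin{equation}\label{eq:gauge}
 0\le\qq^\lambda(\e^{\im\phi}f)-\qq^\lambda(f)
 \le\int_\Omega(H^\lambda f)^2\,\sigma\nabla\phi\cdot\nabla\phi\dd z .
\end{equation}
The function $|H^\lambda(\e^{\im\phi}f)|$ lies in $F+\HS$
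by~\eqref{eq:closure}, and taking the modulus does not increase the
energy. This proves the first inequality. Next, $H^\lambda f-F$ is a
bounded element of $\HS$. Applying~\eqref{eq:closure} to uniformly
bounded approximants multiplied by $\e^{\im\phi}$, we find that
$\e^{\im\phi}H^\lambda f$ is a competitor for $\e^{\im\phi}f$. Since
$H^\lambda f$ is real, its energy gives the second inequality.

The right side of~\eqref{eq:gauge} tends to zero as
$\lambda\to\infty$, by Lemma~\ref{lem:harm} and dominated convergence.
Combining this with~\eqref{eq:theta} and monotone convergence, we
obtain
\begin{equation}\label{eq:cos}
 \qq_\sigma(\e^{\im\phi}f)-\qq_\sigma(f)
 =\int\bigl(1-\cos(\phi(x)-\phi(y))\bigr)f(x)f(y)\dd J_\sigma(x,y).
\end{equation}

A jump form $\qj_J$ satisfies the same identity with $J$ in place of
$J_\sigma$. Take $f=f_1+f_2$, where $f_1,f_2\ge0$ have disjoint
supports, and let $\phi=\pi$ on $\supp f_1$ and $\phi=0$ on
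$\supp f_2$. If $\qq_\sigma=\qj_J$, it follows that $J$ and $J_\sigma$
agree on all such $f_1\otimes f_2$. This proves~(a).

For~(b), take $f=1$ in~\eqref{eq:cos}, replace $\phi$ by $\eps\phi$,
and divide by $\eps^2$. As $\qq_\sigma$ annihilates constants, the
left side is $\qq_\sigma((\e^{\im\eps\phi}-1)/\eps)$. It tends to
$\qq_\sigma(\phi)$, because $\qq_\sigma$ is continuous in the $C^1$
norm. The right side tends to
$\frac12\int(\phi(x)-\phi(y))^2\dd J_\sigma$ by monotone convergence.
The coordinate functions show that $J_\sigma$ is a jump measure.
\end{proof}

\section{Realisation of jump forms}\label{sec:suff}

We turn to the converse. Throughout this section we assume:
\begin{equation}\label{eq:hyp}
 \parbox{0.84\textwidth}{$\omega$ is a finite measure; $\theta\ge1$ is
 virtually lower semicontinuous; $\theta\ge b$ for some completely
 positive, diagonally singular kernel $b$; and the off-diagonal part
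 $J$ of $\theta\,\omega\otimes\omega$ is a jump measure.}
\end{equation}
Integrals over $\Gamma$ and $\Gamma\times\Gamma$, and inequalities
involving $\theta$, refer to $\omega$ and $\omega\otimes\omega$. For a
bounded symmetric kernel $k$ of any sign we write
$\qj_k(f)=\frac12\iint k(x,y)(f(x)-f(y))^2$.

\subsection{The intermediate model}

At each finite stage, a conducting body which stays away from $\Gamma$
is connected to $\Gamma$ by ideal contacts. A \emph{device} $\Dev$ of
height $\delta\in(0,t_0/2]$ consists of
\begin{itemize}
\item a finite measure $\mu$ with compact support in $\{t\ge\delta\}$;
\item finitely many distinct \emph{terminals} $v_i\in\{t=\delta\}$,
 possibly none;
\item a number $\rho>0$ and step functions $p_i\ge0$ with
 $\omega_i:=\int p_i>0$.
\end{itemize}
Its \emph{response} is the non-negative quadratic form
\begin{equation*}
 \Lambda(g):=\inf\Bigl\{\int|\nabla u|^2\dd\mu:
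 u\in\Cc(\R^d),\ u(v_i)=g_i\text{ for all }i\Bigr\}.
\end{equation*}
We identify it with a symmetric matrix, which annihilates constant
vectors. With $M=\diag(\omega_i)$, the \emph{kernel} and the
\emph{spread} of the device are
\begin{equation}\label{eq:kernel}
 k:=\rho^2\sum_{i,j}(\Lambda+\rho M)^{-1}_{ij}\,p_i\otimes p_j,
 \qquad
 e(\Dev):=\rho\sum_i\int|x-v_i|^2p_i(x).
\end{equation}
Thus $k$ is a symmetric step kernel.

\begin{lemma}\label{lem:device}
For every bounded Borel function $f$,
\begin{equation*}
 \min_g\Bigl(\Lambda(g)+\rho\sum_i\int(f-g_i)^2p_i\Bigr)=\qj_k(f).
\end{equation*}
In particular, for $F\in\Cc(\R^d)$,
\begin{equation}\label{eq:lower}
 \qj_k(F)\le\int|\nabla F|^2\dd\mu+\|\nabla F\|_\infty^2\,e(\Dev).
\end{equation}
\end{lemma}

\begin{proof}
Completing the square shows that the minimum is
$\rho\int f^2\sum_ip_i-\iint k\,(f\otimes f)$. From
$(\Lambda+\rho M)1=\rho M1$ we get
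$\int k(x,y)\dd\omega(y)=\rho\sum_ip_i(x)$, so this expression equals
$\qj_k(f)$. For~\eqref{eq:lower} take $g_i=F(v_i)$.
\end{proof}

A terminal which is connected to nothing else still contributes
$\rho\,p_i\otimes p_i/\omega_i$ to the kernel. The next lemma shows
that arbitrarily strong contacts can nevertheless be fitted
under~$\theta$. Its proof uses a constrained version of the
variational approach to matrix scaling~\cite{MaO}.

\begin{lemma}\label{lem:contact}
Let $A\subset\Gamma$ be a bounded Borel set and let $\rho,\eta>0$.
There are finitely many step functions $p_i\ge0$, vanishing off $A$
and with $\omega_i=\int p_i>0$, such that
\begin{equation*}
 \sum_ip_i\le1,\qquad
 \int_A\Bigl(1-\sum_ip_i\Bigr)\le2\eta,\qquad
 \rho\sum_i\frac{p_i\otimes p_i}{\omega_i}\le2\theta .
\end{equation*}
\end{lemma}

\begin{proof}
Let $b_N\uparrow b$ be as in Lemma~\ref{lem:cp}, and put
$C=\rho\,\omega(\Gamma)+\omega(\Gamma)^2$. For some $N$ we have
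\begin{equation}\label{eq:uniform}
 \iint_{E\times E}b_N>C\qquad\text{whenever }\omega(E)\ge\eta .
\end{equation}
Indeed, otherwise there are sets $E_N$ violating this for every $N$.
A subsequence of their indicators converges weakly in $L^2(\omega)$ to
some $g\ge0$ with $\int g\ge\eta$. Each $b_m$ is a Hilbert--Schmidt
kernel, so $\iint b_m\,(g\otimes g)\le C$ for every $m$. Hence
$\iint b\,(g\otimes g)\le C$. This contradicts diagonal singularity on
a set $\{g\ge c\}$, $c>0$, of positive measure.

By Lemma~\ref{lem:cp} there are $U$ with
$\omega(\Gamma\setminus U)\le\eta$ and
$\tilde b=\sum_ia_i\otimes a_i$ with $|\tilde b-b_N|\le1$ on
$U\times U$. Up to a null set, $A\cap U$ is a finite disjoint union of
sets of positive measure on which all $a_i$ are constant. Consider the
functions $h$ which take a constant value in $(0,1]$ on each of these
sets and vanish elsewhere. Among them,
\begin{equation*}
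 \rho\int_{A\cap U}\log h-\frac12\iint\tilde b\,(h\otimes h)
\end{equation*}
attains its maximum. At the maximiser,
\begin{equation*}
 h(x)\int\tilde b(x,y)h(y)\dd\omega(y)\le\rho,
\end{equation*}
with equality where $0<h(x)<1$. For $E=\{h=1\}$ this gives
$\iint_{E\times E}\tilde b\le\rho\,\omega(\Gamma)$. Therefore
$\omega(E)<\eta$ by~\eqref{eq:uniform}.

Now put $p_i=\rho^{-1}(\int ha_i)\,ha_i$, omitting the functions with
zero integral. Their sum is at most one, and it equals one almost
everywhere on $(A\cap U)\setminus E$. Moreover,
\begin{equation*}
 \rho\sum_i\frac{p_i\otimes p_i}{\omega_i}=(h\otimes h)\,\tilde b
 \le b+1\le2\theta. \qedhere
\end{equation*}
\end{proof}

\subsection{Wires and their thickening}

We next represent finite networks by measures. This is the only place
where $d\ge3$ is needed.

\begin{lemma}\label{lem:wire}
Let $0<\delta'<\delta\le t_0/2$ and $S=\{\delta'<t<\delta\}$. Take a
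finite set of nodes in $\{t=\delta\}\cup\{t=\delta'\}$ and a
conductance $c_{vw}\ge0$ for each unordered pair of distinct nodes.
Put $\mathfrak n(u)=\sum c_{vw}(u(v)-u(w))^2$. There is a finite
measure $\nu$, carried by a bounded subset of $S$, such that:
\begin{enumerate}
\item[(a)] $\int|\nabla u|^2\dd\nu\ge\mathfrak n(u)$ for all
 $u\in\Cc(\R^d)$;
\item[(b)] for each such $u$ and each $\eps>0$ there is
 $U\in u+\Cc(S)$ with $\int|\nabla U|^2\dd\nu\le\mathfrak n(u)+\eps$;
\item[(c)] $\nu(B_R)\le C_R\sum c_{vw}\min\{1,|v-w|^2\}$, where the
 sum is restricted to pairs with $\min\{|v|,|w|\}\le R+C_0$.
\end{enumerate}
Here $C_0$ depends only on $\Omega$, and $C_R$ only on $\Omega$ and
$R$.
\end{lemma}

\begin{proof}
We join each pair with $c_{vw}>0$ by an arc. It follows the normals
from $v$ and $w$ to a common height in $(\delta',\delta)$, at total
length at most $2|v-w|$, and runs at that height in between. For
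bounded $\Omega$ the middle part lies over a shortest geodesic of
$\Gamma$. In the half-space let $x,x'$ be the projections of the two
nodes, with $|x|\le|x'|$. Starting over $x$, the middle part follows a
shortest arc on the sphere of radius $|x|$ to the ray through $x'$,
and then that ray.

Replace the middle parts by finely inscribed polygons and move all
interior corners slightly into general position. Since $d\ge3$, we get
simple polygonal arcs with interiors in $S$ which meet only at common
nodes. In the arc length parametrisation $\gamma\colon[0,\ell]\to\R^d$
they satisfy
\begin{equation}\label{eq:route}
 \ell\le C_0|v-w|,\qquad
 |\gamma(s)|\ge\max\bigl\{\min\{|v|,|w|\},\,s/4\bigr\}-C_0 .
\end{equation}
For bounded $\Omega$ the second bound is trivial. In the half-space it
holds because, before the perturbation, a point whose projection has
norm $r$ satisfies $r\ge|x|$ and $s\le\pi r+2$.

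On each arc put the measure $m(s)\dd s$ with
\begin{equation*}
 m(s)=c_{vw}\,\frac{\ell}{1+\ell}\,(1+s)^2,
 \qquad\text{so that}\qquad
 \int_0^\ell\frac{\mathrm ds}{m(s)}=\frac1{c_{vw}},
\end{equation*}
and let $\nu$ be the sum of these measures. Then~(a) is the
Cauchy--Schwarz inequality. By~\eqref{eq:route}, only the pairs listed
in~(c) and only parameters $s\le4(R+C_0)$ contribute to $\nu(B_R)$.
This gives~(c).

To prove~(b), let $\psi$ be the function on $[0,\ell]$ which has the
end values of $u\circ\gamma$ and for which $m\psi'$ is constant. Then
$\int m\psi'^2\dd s=c_{vw}(u(v)-u(w))^2$. Adding bump functions to
$u$, we may assume that $u=\psi$ at the corners as well. Near a
straight piece use coordinates $s$ along it and $y$ across it, and
replace $u$ by
\begin{equation*}
 U=u+\chi(s)\zeta(y)\bigl(\psi(s)-u\bigr).
\end{equation*}
Here $0\le\chi\le1$ has compact support in the open piece, equals one
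at distance at least $a$ from its ends, and satisfies
$|\chi'|\le C/a$. The cut-off $\zeta$ equals one near $y=0$. Its
support is so small that these modifications have disjoint supports in
$S$ and meet no other piece. Where $\chi'\ne0$ on the piece we have
$\psi-u=O(a)$. Hence $|\nabla U|$ is bounded on the piece uniformly in
$a$, and it equals $|\psi'|$ outside a set of length $2a$. Letting
$a\to0$ proves~(b).
\end{proof}

Wires are thickened by averaging over diffeomorphisms, as in de Rham's
regularisation~\cite{dR}. The terminals stay fixed in the process.

\begin{lemma}\label{lem:smooth}
Let a device of height $\delta'$ have measure $\mu$, and let
$\delta'<\delta\le t_0/2$. Assume that $\mu$ is carried by
$\{t>\delta'\}$ and has a smooth density on $\{t>\delta\}$. Let
$0\le\beta\in\Cc(\{t>\delta'\})$. For small $\eps>0$ there are finite,
compactly supported measures $\mu^\eps\ge\eps\beta\dd z$ such that:
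\begin{enumerate}
\item[(a)] $\mu^\eps$ is carried by $\{t>\delta'\}$, has a smooth
 density there, and equals $\mu+\eps\beta\dd z$ on $\{t>2\delta\}$;
\item[(b)] $|\int g\dd(\mu^\eps-\mu)|\le C\eps\|g\|_{C^1(\R^d)}$, with
 $C$ independent of $g$ and $\eps$;
\item[(c)] the kernel of the device with $\mu^\eps$ in place of $\mu$
 converges uniformly to the original kernel as $\eps\to0$.
\end{enumerate}
\end{lemma}

\begin{proof}
Let $h\ge0$ be a smooth function of $t$, extended by zero to $\R^d$,
which is positive exactly on $S=\{\delta'<t<2\delta\}$. Suppose that
$\eps\|\nabla h\|_\infty\le1/2$ and $|y|\le1$. Then
$\Phi_y(z)=z+\eps h(z)y$ is a diffeomorphism of $\R^d$. It is the
identity off $S$ and hence preserves $S$. With a smooth probability
density $\zeta$ supported in the unit ball, put
\begin{equation*}
 \mu^\eps:=\int(\Phi_y)_*\mu\;\zeta(y)\dd y+\eps\beta\dd z .
\end{equation*}
Property~(b) is immediate, and in~(a) only smoothness needs proof.

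Split $\mu=\mu_1+\mu_2$, where $\mu_1$ has a density in
$\Cc(\Omega)$ and $\mu_2$ is carried by $\{\delta'<t\le3\delta/2\}$.
The average of $\mu_1$ is smooth. The average of $\mu_2$ vanishes near
$\{t\ge2\delta\}$ for small $\eps$, and its density at $z'$ is
\begin{equation*}
 \int\bigl(\eps h(z)\bigr)^{-d}\,
 \zeta\Bigl(\frac{z'-z}{\eps h(z)}\Bigr)\dd\mu_2(z).
\end{equation*}
Only points with $h(z)\ge\frac23h(z')$ contribute, so this density is
smooth on $S$.

For~(c), let $u\in\Cc(\R^d)$ and
$\bar u=\int u\circ\Phi_y\,\zeta(y)\dd y$. Then $\bar u=u$ at the
terminals, and Jensen's inequality gives
\begin{equation*}
 \int|\nabla\bar u|^2\dd\mu
 \le(1+\eps\|\nabla h\|_\infty)^2\int|\nabla u|^2\dd\mu^\eps .
\end{equation*}
Thus the responses satisfy $\liminf\Lambda^\eps(g)\ge\Lambda(g)$.
Applying~(b) to $|\nabla u|^2$ for a fixed competitor $u$ gives
$\limsup\Lambda^\eps(g)\le\Lambda(g)$. Hence $\Lambda^\eps\to\Lambda$,
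and~(c) follows from~\eqref{eq:kernel}.
\end{proof}

\subsection{The iteration}

The following lemma adds one layer. It turns the ideal contacts into
wires, raises the kernel from $k$ to approximately $L$, and attaches
new ideal contacts closer to $\Gamma$.

\begin{lemma}\label{lem:step}
Let $\Dev$ be a device with height $\delta$, measure $\mu$ and kernel
$k$. Let $L$ be a symmetric step kernel such that $L\ge\max\{k,0\}$
and $L\le\alpha\theta$ for some $\alpha<1$. Let
$\mathcal F\subset\Cc(\R^d)$ be finite and let $\eps>0$.

Then there is a device $\Dev'$, of arbitrarily small height
$\delta'<\delta$, with measure $\mu+\nu$ and kernel $k'$, such that
$\nu$ is carried by $\{\delta'<t<\delta\}$ and:
\begin{enumerate}
\item[(a)] $k'\le\alpha'\theta$ for some $\alpha'<1$, and
 $\iint(L-k')_+<\eps$;
\item[(b)] $e(\Dev')\le\eps$;
\item[(c)] for each $F\in\mathcal F$ there is $U\in\Cc(\R^d)$, equal
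 to $F$ near $\{t\le\delta'\}$, with
 $\int|\nabla U|^2\dd(\mu+\nu)\le\qj_J(F)+\eps$;
\item[(d)] for every $R$,
 \begin{equation*}
  \nu(B_R)\le C_R\Bigl(e(\Dev)+\eps+\iint w_{R+C_0+1}\,(L-k)\Bigr),
 \end{equation*}
 where $C_R$ depends only on $\Omega$ and $R$.
\end{enumerate}
\end{lemma}

\begin{proof}
We choose, in this order, a small $\eps_1\le1$, a large $\rho'$, and
small $r\le1/3$ and $\eta$. The height $\delta'<\delta$ may be any
number in $(0,r]$.

\emph{The new contacts.} Take a bounded Borel set $W$ such that all
$p_i$ vanish off $W$ and $L$ vanishes off $W\times W$. Partition $W$
into finitely many cells of diameter at most $r$, so that each $p_i$
is constant on cells and $L$ on products of cells. Apply
Lemma~\ref{lem:contact} to every cell, with strength $2\rho'/\eps_1$.
We obtain step functions $p'_l$, each supported in one cell, with
integrals $\omega'_l>0$, such that
\begin{equation}\label{eq:newcontact}
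 \phi:=\sum_lp'_l\le\1_W,\qquad
 \int_W(1-\phi)\le\eta,\qquad
 \rho'\sum_l\frac{p'_l\otimes p'_l}{\omega'_l}\le\eps_1\theta .
\end{equation}
Choose distinct terminals $v'_l\in\{t=\delta'\}$ with
$|v'_l-x|\le3r$ for all $x$ in the cell of $p'_l$. Then
$e(\Dev')\le9\rho'r^2\omega(\Gamma)$, which gives~(b) for small $r$.

\emph{The new network.} Let $\nu$ be given by Lemma~\ref{lem:wire} for
the conductances
\begin{equation*}
 c_{il}=\rho\int p_ip'_l\quad\text{between $v_i$ and $v'_l$},\qquad
 c'_{lm}=\iint(L-k)\,(p'_l\otimes p'_m)
 \quad\text{between $v'_l$ and $v'_m$}.
\end{equation*}
The response of $\mu+\nu$ at the new terminals is
\begin{equation}\label{eq:response}
 \Lambda'(g')=\min_g\Bigl(\Lambda(g)+\sum_{i,l}c_{il}(g_i-g'_l)^2\Bigr)
 +\frac12\sum_{l,m}c'_{lm}(g'_l-g'_m)^2 .
\end{equation}
The inequality $\ge$ follows from Lemma~\ref{lem:wire}(a). For the
converse, take any $F\in\Cc(\R^d)$ with $F(v'_l)=g'_l$, the minimising
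$g$, and an almost optimal $u$ for $\Lambda(g)$. A cut-off in $t$
produces a function equal to $u$ near $\{t\ge\delta\}$ and to $F$ near
$\{t\le\delta'\}$. To this function we apply Lemma~\ref{lem:wire}(b).
The argument shows in addition that $\Lambda'(g')$ is approached by
competitors which equal $F$ near $\{t\le\delta'\}$.

We evaluate the minimum in~\eqref{eq:response} by the computation of
Lemma~\ref{lem:device}, with $(\Gamma,\omega)$ replaced by the set of
indices $l$ with weights $\omega'_l$. Let $k^\phi$ be defined
by~\eqref{eq:kernel} with $\diag(\int p_i\phi)$ in place of $M$. For
small $\eta$ we have $|k^\phi-k|\le\eps_1$. The result is
\begin{equation}\label{eq:response2}
 \Lambda'(g')=\frac12\sum_{l,m}L'_{lm}\,\omega'_l\omega'_m(g'_l-g'_m)^2,
\end{equation}
where $L'_{lm}$ is the value of $L+k^\phi-k$ on the product of the
cells of $p'_l$ and $p'_m$.

\emph{The new kernel.} Put $M'=\diag(\omega'_l)$ and $T=L'M'$, and let
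$D$ be the diagonal matrix of the row sums of $T$. Then
$\Lambda'=M'(D-T)$. The norms of $T$ and $D$ on $\ell^\infty$ are at
most $(\|L\|_\infty+1)\,\omega(\Gamma)$. For large $\rho'$ the
diagonal matrix $G=\rho'(\rho'+D)^{-1}$ satisfies $0\le G\le2$, and
the Neumann series gives
\begin{equation*}
 \rho'^2(\Lambda'+\rho'M')^{-1}
 =\rho'GM'^{-1}+\sum_{q\ge0}\Bigl(\frac{GT}{\rho'}\Bigr)^{q}GL'G .
\end{equation*}
The series differs from $L'$ entrywise by at most $C/\rho'$. The
constant $C$ depends only on $\|L\|_\infty$ and $\omega(\Gamma)$, and
not on the cells or contacts. We may therefore fix $\rho'$ in advance
so that $C/\rho'\le\eps_1$. Using~\eqref{eq:newcontact}, $L\ge0$ and
$\theta\ge1$, we get
\begin{equation*}
 (\phi\otimes\phi)L-2\eps_1\le k'\le L+2\eps_1+2\eps_1\theta
 \le(\alpha+4\eps_1)\,\theta .
\end{equation*}
In particular,
$\iint(L-k')_+\le2\eps_1\omega(\Gamma)^2
+2\eta\|L\|_\infty\omega(\Gamma)$.
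This proves~(a) for small $\eps_1$ and $\eta$.

\emph{The remaining estimates.} For $F\in\mathcal F$ and
$g'_l=F(v'_l)$, formula~\eqref{eq:response2} gives
\begin{equation*}
 \Lambda'(g')\le\frac12\iint(L+\eps_1)
 \Bigl(\bigl(F(x)-F(y)\bigr)^2+C_Fr\Bigr).
\end{equation*}
Since $L\le\theta$, this is less than $\qj_J(F)+\eps$ for small
$\eps_1$ and $r$. The competitors described
after~\eqref{eq:response} now give~(c).

Finally,
\begin{equation*}
 \sum_{i,l}c_{il}|v_i-v'_l|^2\le2e(\Dev)+18r^2\rho\sum_i\omega_i .
\end{equation*}
The sum of $c'_{lm}\min\{1,|v'_l-v'_m|^2\}$ over the pairs with
$\min\{|v'_l|,|v'_m|\}\le R+C_0$ is at most
$\iint(L-k)(2w_{R+C_0+1}+72r^2)$. For small $r$, chosen independently
of $R$, Lemma~\ref{lem:wire}(c) yields~(d).
\end{proof}

\begin{theorem}\label{thm:suff}
Assume~\eqref{eq:hyp}. Let $Z\subset\Omega$ be compact and let
$\sigma_0$ be a smooth positive function on $\Omega$. Then there is a
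smooth scalar conductivity $\sigma$ with $\sigma=\sigma_0$ on $Z$ and
$\qq_\sigma=\qj_J$.
\end{theorem}

\begin{proof}
We fix three sequences:
\begin{itemize}
\item symmetric step kernels $s_j\ge0$ increasing to $\theta$;
\item functions $F_j\in\Cc(\R^d)$ which contain a $C^1$-dense subset
 of $\Cc(B_R)$ for each integer $R$;
\item functions $0\le\beta_j\in\Cc(\Omega)$ whose supports are locally
 finite in $\Omega$ and for which
 $\bigcup_j\{\beta_j>0\}=\Omega\setminus Z$.
\end{itemize}

\emph{Construction.} We define devices $\Dev_j$ with heights
$\delta_j$, measures $\mu_j$ and kernels $k_j\le\alpha_j\theta$,
$\alpha_j<1$. Each $\mu_j$ will be carried by $\{t>\delta_j\}$ and
have a smooth density there. The device $\Dev_1$ has no terminals, so
$k_1=0$. Its measure is $\chi\sigma_0\dd z$, where
$0\le\chi\in\Cc(\Omega)$ equals one on $Z$. Its height is so small
that $\supp\chi\subset\{t>2\delta_1\}$.

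Given $\Dev_j$, apply Lemma~\ref{lem:step} with
\begin{equation*}
 L_j=\max\{k_j,(1-2^{-j})s_j\},\qquad
 \mathcal F=\{F_1,\dots,F_j\},\qquad\eps=2^{-j}.
\end{equation*}
Choose the new height $\delta_{j+1}\le\delta_j/2$ so that
$\supp\beta_j\subset\{t>2\delta_{j+1}\}$. This gives a measure $\nu_j$
and competitors $U_{ij}$ for $F_i$, $i\le j$. Then apply
Lemma~\ref{lem:smooth} to $\mu_j+\nu_j$, with $\delta=\delta_j$,
$\beta=\beta_j$ and a small $\eps_j$. Call the resulting device
$\Dev_{j+1}$, and write its measure as
\begin{equation*}
 \mu_{j+1}=\mu_j+\nu_j+\lambda_j .
\end{equation*}
Since $\theta\ge1$ and $\omega$ is finite, property~(a) of
Lemma~\ref{lem:step} survives uniformly small changes of the kernel.
For small $\eps_j$ we therefore have
\begin{equation}\label{eq:induction}
 k_{j+1}\le\alpha_{j+1}\theta,\qquad
 \iint(L_j-k_{j+1})_+\le2^{-j},\qquad
 e(\Dev_{j+1})\le2^{-j},
\end{equation}
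with $\alpha_{j+1}<1$. Decreasing $\eps_j$ further, we also arrange
that
\begin{equation}\label{eq:errors}
 \Bigl|\int g\dd\lambda_j\Bigr|\le2^{-j}\delta_j\|g\|_{C^1},
 \qquad
 \Bigl|\int|\nabla U_{il}|^2\dd\lambda_j\Bigr|\le2^{-j}
\end{equation}
for all $g$ and all $i\le l\le j$.

\emph{The limit.} For $l\ge j$ we have
$\mu_l=\mu_j+\sum_{j\le i<l}\eps_i\beta_i\dd z$ on $\{t>2\delta_j\}$.
The measures thus stabilise on each compact subset of $\Omega$, to a
measure $\sigma\dd z$ with $\sigma$ smooth. We have $\sigma=\sigma_0$
on $Z$ and $\sigma\ge\eps_j\beta_j$ for all $j$, so $\sigma>0$.

Since $L_j-k_j\le(k_{j+1}-k_j)+(L_j-k_{j+1})_+$, telescoping
and~\eqref{eq:induction} give
\begin{equation*}
 \sum_j\iint w_R\,(L_j-k_j)\le\int w_R\dd J+1<\infty .
\end{equation*}
By Lemma~\ref{lem:step}(d), it follows that
\begin{equation}\label{eq:summable}
 \sum_j\nu_j(B_R)<\infty\qquad\text{for every }R.
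\end{equation}
Take a cut-off $0\le g\le1$ which equals one on
$B_R\cap\{t\le\delta_j/2\}$, vanishes on $\{t\ge\delta_j\}$ and off
$B_{R+1}$, and has $\|g\|_{C^1}\le C/\delta_j$. Then
$\int g\dd\mu_j=0$, and~\eqref{eq:errors} yields
\begin{equation*}
 \sup_l\mu_l\bigl(B_R\cap\{t\le\delta_j/2\}\bigr)
 \le\sum_{i\ge j}\bigl(\nu_i(B_{R+1})+C2^{-i}\bigr).
\end{equation*}
The right side tends to zero as $j\to\infty$. Hence $\sigma$ is
integrable over $\Omega\cap B_R$, so it is a conductivity, and
\begin{equation}\label{eq:limit}
 \int|\nabla F|^2\dd\mu_j\to\qd(F)\qquad\text{for all }F\in\Cc(\R^d).
\end{equation}

\emph{Equality of the forms.} Let $F\in\Cc(\R^d)$.
By~\eqref{eq:induction},
\begin{equation*}
 \qj_{k_{j+1}}(F)\ge(1-2^{-j})\,\qj_{s_j}(F)-2^{1-j}\|F\|_\infty^2,
\end{equation*}
and the right side tends to $\qj_J(F)$. Together with~\eqref{eq:lower}
and~\eqref{eq:limit}, this shows $\qj_J(F)\le\qd(F)$. Therefore
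$\qj_J\le\qq_\sigma$.

Conversely, let $i\le j$. The function $U_{ij}$ agrees with $F_i$ near
$\{t\le\delta_{j+1}\}$, a set which contains $\Gamma$ and carries all
$\nu_l$ with $l>j$. Lemma~\ref{lem:step}(c), \eqref{eq:errors}
and~\eqref{eq:limit} give
\begin{equation*}
 \qq_\sigma(F_i|_\Gamma)\le\qd(U_{ij})
 \le\qj_J(F_i)+3\cdot2^{-j}+\sum_{l>j}\int|\nabla F_i|^2\dd\nu_l .
\end{equation*}
By~\eqref{eq:summable}, the last two terms vanish as $j\to\infty$.
Both forms are bounded by $C_R\|F\|_{C^1}^2$ on $\Cc(B_R)$, so
$\qq_\sigma\le\qj_J$ follows by density.
\end{proof}

\section{Characterisation of the range}\label{sec:char}

Putting the two directions together, we arrive at the main result.

\begin{theorem}\label{thm:main}
Let $d\ge3$, and let $\Omega\subset\R^d$ be the half-space or a
bounded domain with smooth connected boundary. For a jump measure $J$
the following are equivalent.
\begin{enumerate}
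\item[(i)] $\qj_J=\qq_\sigma$ for some conductivity $\sigma$.
\item[(ii)] $J=\theta\,\omega\otimes\omega$ off the diagonal, where
 $\omega$ is a finite measure and $\theta\ge1$ is completely positive
 and diagonally singular.
\item[(iii)] $J=\theta\,\omega\otimes\omega$ off the diagonal, where
 $\omega$ is a finite measure and $\theta\ge1$ is virtually lower
 semicontinuous and dominates a completely positive, diagonally
 singular kernel.
\item[(iv)] $\qj_J=\qq_\sigma$ for a smooth scalar conductivity
 $\sigma$, which may be chosen to agree with any given smooth positive
 function on any given compact subset of $\Omega$.
\end{enumerate}
If $\Omega$ is bounded, the forms $\qj_J$ with these properties are
all the Dirichlet-to-Neumann forms of conductivities on $\Omega$.
\end{theorem}

\begin{proof}
The implication (i)$\Rightarrow$(ii) and the last statement follow
from Theorem~\ref{thm:nec}. Lemma~\ref{lem:cp} gives
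(ii)$\Rightarrow$(iii), Theorem~\ref{thm:suff} gives
(iii)$\Rightarrow$(iv), and (iv)$\Rightarrow$(i) is trivial.
\end{proof}

\begin{remark}
Within our class, anisotropy and interior roughness do not enlarge the
range, and the map places no restriction on the conductivity in a
given compact set. Non-uniqueness as such has been announced
in~\cite{OA}, for $d=3$, even among uniformly elliptic measurable
scalar conductivities.
\end{remark}

Let us specialise to $J=K\dd x\dd y\ne0$, where $\mathrm dx$ is the
surface measure on $\Gamma$. If~(ii) holds, then $\omega$ is not a
point mass. Since $\omega\otimes\omega\le J$ off the diagonal,
$\omega$ cannot charge a set of surface measure zero. Thus
\begin{equation}\label{eq:ac}
 \omega=a\dd x,\qquad K=\theta\,(a\otimes a)\ge a\otimes a
\end{equation}
for some $a\ge0$. In particular $K$ is completely positive, and hence
virtually lower semicontinuous, relative to the null sets of surface
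measure.

\begin{corollary}\label{cor:kernel}
Let $J=K\dd x\dd y$ be a jump measure with
$K(x,y)\ge\kappa(|x-y|)$, where $\kappa\colon(0,\infty)\to(0,\infty)$
is non-increasing and $\int_0^1\kappa(r)r^{n-1}\dd r=\infty$. Then
$\qj_J$ is a Dirichlet-to-Neumann form if and only if $K$ is virtually
lower semicontinuous. In particular, it is one whenever $K$ is lower
semicontinuous off the diagonal.
\end{corollary}

\begin{proof}
Necessity has just been shown. For sufficiency put
$a(x)=\e^{-|x|}\min\{1,\kappa(2|x|+1)\}$. Then $\omega=a\dd x$ is
finite and $\theta=K/(a\otimes a)\ge1$. This kernel is virtually lower
semicontinuous, because $1/a$ is an increasing limit of step
functions.

Let $r_l=2^{-l}$ and $\kappa_l=\kappa(r_l)$. Let $\mathcal Q_l$ be the
partition of $\Gamma$ cut out by a grid of cubes of diameter $r_l$.
Then
\begin{equation*}
 b:=\sum_{l\ge1}(\kappa_l-\kappa_{l-1})
 \sum_{Q\in\mathcal Q_l}\1_Q\otimes\1_Q\le K
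\end{equation*}
almost everywhere. A bounded set $E$ meets at most $Cr_l^{-n}$ members
of $\mathcal Q_l$. By the Cauchy--Schwarz inequality,
\begin{equation*}
 \iint_{E\times E}b\dd x\dd y
 \ge C^{-1}|E|^2\sum_{l\ge1}(\kappa_l-\kappa_{l-1})\,r_l^n .
\end{equation*}
The assumption on $\kappa$ gives $\sum_l\kappa_lr_l^n=\infty$, so the
last series diverges by summation by parts. Thus $b/(a\otimes a)$ is a
completely positive, diagonally singular minorant of $\theta$, and
condition~(iii) holds.
\end{proof}

For translation invariant operators, virtual lower semicontinuity
becomes the ordinary one.

\begin{corollary}\label{cor:levy}
Let $n\ge2$, and let $k\ge0$ be an even function on $\R^n$ with
$0<\int\min\{1,|z|^2\}\,k(z)\dd z<\infty$. Assume that near the origin
$k$ is comparable to a radial non-increasing function. Then the jump
form with kernel $k(x-y)$ is the Dirichlet-to-Neumann form of a
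conductivity in the half-space if and only if $\int k\dd z=\infty$ and
$k$ agrees almost everywhere with a lower semicontinuous function
$\R^n\to(0,\infty]$.
\end{corollary}

\begin{proof}
Under the two conditions, the essential infimum $\kappa(r)$ of $k$
over $\{|z|\le r\}$ is positive. By the comparability assumption,
$\kappa(|z|)$ is not integrable at the origin. So
Corollary~\ref{cor:kernel} applies.

Conversely, let $K(x,y)=k(x-y)$ satisfy~\eqref{eq:ac}. As
$\int K(x,y)\dd y>0$ for all $x$, we have $a>0$ almost everywhere.
Diagonal singularity on a ball forces $\int k\dd z=\infty$. Write
$K=\sup_jc_j\1_{A_j}\otimes\1_{B_j}$ almost everywhere.
By~\eqref{eq:ac} we may include in this family the kernels
$l^{-2}\1_{E_l}\otimes\1_{E_l}$, where $E_l=\{|x|<l,\ a(x)>1/l\}$.

The sets $O_j=\{z:|A_j\cap(B_j+z)|>0\}$ are open. By Fubini's theorem,
$k\ge c_j$ almost everywhere on $O_j$, and $x-y\in O_j$ for almost all
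$(x,y)\in A_j\times B_j$. Hence $k$ agrees almost everywhere with the
lower semicontinuous function $\sup_jc_j\1_{O_j}$. This function is
positive at every $z$, since $|E_l\cap(E_l+z)|>0$ for large $l$.
\end{proof}

\begin{remark}
Every positive, radial, non-increasing L\'evy density of infinite mass
satisfies the conditions. This covers $\psi(-\Delta)$ for every
unbounded Bernstein function of the form
$\psi(\lambda)=\int_0^\infty(1-\e^{-\lambda s})\dd\Pi(s)$, because its
density
$k(z)=\int(4\pi s)^{-n/2}\e^{-|z|^2/4s}\dd\Pi(s)$ has mass
$\Pi((0,\infty))=\infty$. Conductivities depending on $t$ alone give
only the complete Bernstein functions~\cite{KM}.

On the other hand, the truncated kernel $|z|^{-n-2s}\1_{\{|z|<1\}}$,
$0<s<1$, has no extension. Neither has $(1+\1_N(z))|z|^{-n-2s}$, where
$N=-N$ is a compact, nowhere dense subset of $\R^n\setminus\{0\}$ of
positive measure. Indeed, a lower semicontinuous version would make
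$N$ agree almost everywhere with a non-empty open set. So
comparability with the fractional Laplacian, even within a factor of
two, does not guarantee an extension.
\end{remark}

\begin{thebibliography}{CMMS26}

\bibitem[CS07]{CS} L.~Caffarelli and L.~Silvestre, \emph{An extension
problem related to the fractional Laplacian}, Comm. Partial
Differential Equations \textbf{32} (2007), 1245--1260.

\bibitem[Ca80]{Ca} A.~P. Calder\'on, \emph{On an inverse boundary
value problem}, Seminar on Numerical Analysis and its Applications to
Continuum Physics, Soc. Brasil. Mat., Rio de Janeiro, 1980, 65--73.

\bibitem[CES02]{CES} M.~Camar-Eddine and P.~Seppecher, \emph{Closure
of the set of diffusion functionals with respect to the
Mosco-convergence}, Math. Models Methods Appl. Sci. \textbf{12}
(2002), 1153--1176.

\bibitem[CMMS26]{CMMS} C.~Castro, F.~Maci\`a, C.~Mero\~no and
D.~S\'anchez-Mendoza, \emph{Characterization of Dirichlet-to-Neumann
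maps via the Born approximation}, arXiv:2601.11975.

\bibitem[CF12]{CF} Z.-Q. Chen and M.~Fukushima, \emph{Symmetric Markov
processes, time change, and boundary theory}, Princeton University
Press, 2012.

\bibitem[CdV94]{CdV} Y.~Colin de Verdi\`ere, \emph{R\'eseaux
\'electriques planaires I}, Comment. Math. Helv. \textbf{69} (1994),
351--374.

\bibitem[dR84]{dR} G.~de Rham, \emph{Differentiable manifolds},
Springer, 1984.

\bibitem[DU77]{DU} J.~Diestel and J.~J. Uhl, \emph{Vector measures},
American Mathematical Society, 1977.

\bibitem[Do62]{Do} J.~L. Doob, \emph{Boundary properties of functions
with finite Dirichlet integrals}, Ann. Inst. Fourier \textbf{12}
(1962), 573--621.

\bibitem[EP09]{EP} P.~Exner and O.~Post, \emph{Approximation of
quantum graph vertex couplings by scaled Schr\"odinger operators on
thin branched manifolds}, J. Phys. A \textbf{42} (2009), 415305.

\bibitem[GT83]{GT} D.~Gilbarg and N.~S. Trudinger, \emph{Elliptic
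partial differential equations of second order}, 2nd ed., Springer,
1983.

\bibitem[IM98]{IM} D.~Ingerman and J.~A. Morrow, \emph{On a
characterization of the kernel of the Dirichlet-to-Neumann map for a
planar region}, SIAM J. Math. Anal. \textbf{29} (1998), 106--115.

\bibitem[KaM23]{KaM} N.~Kajino and M.~Murugan, \emph{Heat kernel
estimates for boundary traces of reflected diffusions on uniform
domains}, arXiv:2312.08546.

\bibitem[Kw19]{Kw} M.~Kwa\'snicki, \emph{Harmonic extension technique
for non-symmetric operators with completely monotone kernels},
arXiv:1907.11444.

\bibitem[KM18]{KM} M.~Kwa\'snicki and J.~Mucha, \emph{Extension
technique for complete Bernstein functions of the Laplace operator},
J. Evol. Equ. \textbf{18} (2018), 1341--1379.

\bibitem[MaO68]{MaO} A.~W. Marshall and I.~Olkin, \emph{Scaling of
matrices to achieve specified row and column sums}, Numer. Math.
\textbf{12} (1968), 83--90.

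\bibitem[MO69]{MO} S.~A. Molchanov and E.~Ostrovskii, \emph{Symmetric
stable processes as traces of degenerate diffusion processes}, Theory
Probab. Appl. \textbf{14} (1969), 128--131.

\bibitem[Mo94]{Mo} U.~Mosco, \emph{Composite media and asymptotic
Dirichlet forms}, J. Funct. Anal. \textbf{123} (1994), 368--421.

\bibitem[OA26]{OA} OpenAI, \emph{Nonuniqueness for bounded measurable
scalar conductivities in three dimensions}, preprint (2026),
\texttt{github.com/openai/math}.

\bibitem[ST10]{ST} P.~R. Stinga and J.~L. Torrea, \emph{Extension
problem and Harnack's inequality for some fractional operators}, Comm.
Partial Differential Equations \textbf{35} (2010), 2092--2122.

\bibitem[VZP14]{VZP} A.~M. Vershik, P.~B. Zatitskiy and F.~V. Petrov,
\emph{Virtual continuity of measurable functions and its
applications}, Russian Math. Surveys \textbf{69} (2014), 1031--1063.

\end{thebibliography}

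\end{document}
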